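\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\dd}{\partial}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\begin{document}

\title[Binomial bounds for Koszul algebras]
{Binomial bounds for the Betti numbers \\ of commutative Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

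\begin{abstract}
For a Koszul algebra of characteristic zero, defined by $g$ quadrics that
generate an ideal of height $c$, we prove that the $i$th Betti number is at
most $\binom{4g}i$. We also prove that the projective dimension is at most
$g+O(c\log c)$ and that the sum of the Betti numbers is at most
$2^{g+O(c\log c)}$. Thus the bounds $g$ and $2^g$, which a question of
Avramov, Conca, and Iyengar predicts, hold up to an error that depends only
on the height.
\end{abstract}

\maketitle

Let $k$ be a field of characteristic zero, $Q=k[x_1,\dots,x_n]$ a standard
graded polynomial ring, and $J$ a homogeneous ideal with
$0\ne J\subseteq(Q_+)^2$. The size of the minimal free resolution of $R=Q/J$
over $Q$ is measured by the numbers
\[
\beta_{i,j}=\rank_k\Tor^Q_i(k,R)_j\,,\qquad
\beta_i=\sum_j\beta_{i,j}\,,\qquad p=\pd_QR\,.
\]
The algebra $R$ is \emph{Koszul} if $\Tor^R_i(k,k)_j=0$ for $j\ne i$. In that
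case $J$ is minimally generated by quadrics $f_1,\dots,f_g$. When these are
monomials, the Taylor resolution gives
\begin{equation}\tag{$*$}\label{eq:aci}
\beta_i\le\binom gi\quad\text{for all }i\,,\qquad\text{and hence}\qquad
p\le g\quad\text{and}\quad\sum_i\beta_i\le2^g\,.
\end{equation}

The paper \cite{ACI} of Avramov, Conca, and Iyengar bounds the degrees of the
syzygies of a Koszul algebra, and ends by asking whether their number always
obeys \eqref{eq:aci}. The answer is positive for LG-quadratic algebras
\cite{ACI}, for $g\le4$ \cite{BHI,MM}, and for almost complete intersections
\cite{Ma}. For an arbitrary Koszul algebra, Boocher, Hassanzadeh, and Iyengar
\cite{BHI} bound each one of $\beta_{i,i+1}$ and $\beta_{i,2i}$ by $\binom gi$.
We obtain binomial bounds for the entire resolution.

Let $c$ denote the height of $J$, and $\ell$ the rank of the Jacobian matrix of
$f_1,\dots,f_g$. The number $\ell$ is the analytic spread of $J$, and one has
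$1\le c\le\ell\le g$.

\begin{mtheorem}
If $R$ is Koszul, then the following hold for all integers $i,d\ge0$.
\begin{enumerate}[\rm(1)]
\item
$\beta_{i,i+d}\le\binom gd\binom p{i-d}$, and hence $\beta_i\le\binom{g+p}i$.
\item
$p\le3\ell$ and $\beta_i\le\binom{4g}i$; when $R$ is Cohen-Macaulay,
$\beta_i\le\binom{g+c}i\le\binom{2g}i$.
\item
With $m=\ell+\lfloor c\,(30+6\log_2c)\rfloor$ one has
\[
p\le m-c\,,\qquad\beta_i\le8^c\binom mi\,,\qquad\text{and}\qquad
\sum_i\beta_i\le2^{m+3c}\,.
\]
\end{enumerate}
\end{mtheorem}

By (3), the numbers $p-g$ and $2^{-g}\sum_i\beta_i$ are bounded above on the
class of all Koszul algebras of a given height. This is optimal up to the
value of the constants, see Example \ref{ex:sharp}, and it fails for general
ideals of quadrics, see \ref{ch:nonkoszul}. We do not prove \eqref{eq:aci}
itself, which remains open; Corollary \ref{cor:exact} lists the cases where
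parts of it follow from the theorem.

The theorem is proved in Section \ref{sec:betti}. It rests on a formula for
cycles that span the Koszul homology of $R$, obtained in Section
\ref{sec:cycles} from the homotopy Lie algebra $L$ of $R$. The formula depends
on a decomposition of $L_1$ into two subspaces, and different decompositions
yield different bounds. The trivial one gives (1). The others come from a
tangent space to the zero set of $J$, found in Section \ref{sec:lie}, and from
the centralizer of a general element of $L_1$, described in Section
\ref{sec:central}. They are combined in Section \ref{sec:pd}.

For the rest of the paper $R$ is Koszul. Field extensions preserve this
property and all the numbers above, so we take $k$ to be algebraically closed.
DG algebras are bigraded and graded-commutative. We write $|y|$ for the
homological degree and $\deg(y)$ for the internal degree, and $C_{i,j}$ for the
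component of $C$ in which these degrees are $i$ and $j$.

\section{Homotopy Lie algebras}\label{sec:lie}

In this section we fix notation for the homotopy Lie algebra of $R$, and record
two of its properties.

\begin{chunk}\label{ch:model}
Let $Q[X]$ be a minimal model of $R$ over $Q$; see \cite[\S7.2]{Av}. It is a
free resolution of $R$, and as an algebra it is free on a set
$X=\bigsqcup_{i\ge1}X_i$, where $X_i$ is a finite set of variables of
homological degree $i$. Set $X_0=\{x_1,\dots,x_n\}$ and $k[X]=k\otimes_QQ[X]$,
so that $\HH(k[X])\cong\Tor^Q(k,R)$.

Since $R$ is Koszul, one has $\deg(v)=|v|+1$ for all $v\in X_0\cup X$; see
\cite[7.2.6]{Av} and \cite[\S3]{BHI}. Therefore, a monomial of bidegree
$(i,i+d)$ is a product of exactly $d$ variables. In particular, $\dd(v)$ is a
quadratic form in the variables.
\end{chunk}

\begin{chunk}\label{ch:lie}
Let $L=\bigoplus_{h\ge1}L_h$ be the vector space with a basis element
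$e_v\in L_{\deg(v)}$ for each $v\in X_0\cup X$. As the differential is
quadratic, $L$ has a structure of graded Lie algebra for which $Q[X]$ is the
cochain algebra of $L$, and $k[X]$ is that of $L_{\ge2}$; see
\cite[\S\S21--23]{FHT}. Elements of $L_h$ have the parity of $h$; thus the
bracket is symmetric on $L_1$.

For a DG algebra $C$, we endow $L\otimes C$ with the operations
\[
[e\otimes y,e'\otimes y']=(-1)^{|y|h'}[e,e']\otimes yy'
\quad\text{and}\quad
\dd(e\otimes y)=(-1)^he\otimes\dd(y)\,,
\]
where $e\in L_h$ and $e'\in L_{h'}$. They turn the spaces
$\fg^q(C)=\prod_hL_h\otimes C_{h-q,h}$ into a pronilpotent DG Lie algebra.
The \emph{coordinates} of an element $\sum_ve_v\otimes y_v$ are the elements
$y_v$ of $C$.

The signs in the bracket of $L$ are normalized by requiring that the element
$a=\sum_ve_v\otimes v$ of $\fg^1(Q[X])$ satisfy the Maurer--Cartan equation
\begin{equation}\label{eq:mc}
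\dd(a)+\tfrac12[a,a]=0\,.
\end{equation}
An element $\sum_ve_v\otimes y_v$ of $\fg^1(C)$ then satisfies this equation
if and only if $v\mapsto y_v$ defines a morphism of DG algebras $Q[X]\to C$.
The morphism factors through $k[X]$ when the component in $L_1\otimes C$ is
zero.
\end{chunk}

\begin{chunk}\label{ch:low}
Set $e_i=e_{x_i}$ and use this basis to identify $L_1$ with $k^n$. Let
$u_1,\dots,u_g$ be the basis of $L_2$ given by the variables in $X_1$, whose
differentials are $f_1,\dots,f_g$. The component of \eqref{eq:mc} in degree two
reads
\[
\tfrac12[z,z]=-\sum_{j=1}^gf_j(z)u_j\quad\text{for}\quad z\in L_1\,.
\]
Thus $\ad z\colon L_1\to L_2$ is given, up to sign, by the Jacobian matrix at
$z$, and the maximal rank of these maps is $\ell$. Also, for a subspace $T$ of
$L_1$ the dimension of $[T,T]$ equals that of the span of the restrictions
$f_1|_T,\dots,f_g|_T$.
\end{chunk}

The first lemma is well known.

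\begin{lemma}\label{lem:square}
If $h\ge3$ is odd and $0\ne\tau\in L_h$, then $[\tau,\tau]\ne0$.
\end{lemma}

\begin{proof}
Let $U$ be the universal enveloping algebra of $L_{\ge2}$. The space
$\Ext_U(k,k)$ is the homology of $k[X]$, so it has finite dimension. Hence the
minimal graded free resolution of $k$ over $U$ is finite. If $[\tau,\tau]=0$,
then $U$ is free over its subalgebra $k[\tau]/(\tau^2)$ by the
Poincar\'e--Birkhoff--Witt theorem. This is impossible, as $k$ has no finite
free resolution over that subalgebra.
\end{proof}

\begin{lemma}\label{lem:tangent}
There is a subspace $T$ of $L_1$ of codimension $c$ with $\dim[T,T]\le c$.
For each $y\in T$ the map $\ad y\colon L_1\to L_2$ has rank at most $2c$.
\end{lemma}

\begin{proof}
Let $V\subseteq k^n$ be an irreducible component of codimension $c$ of the zero
set of $J$, with its reduced structure. Let $T$ be the tangent space to $V$ at
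a smooth point $z$. The differential at $z$ of every $f\in J_2$ vanishes on
$T$. Thus, those $f$ for which it is zero form a subspace $W$ of codimension at
most $c$ in $J_2$.

For $f\in W$ one has $f(z+v)=f(v)$ for all $v$. Given $v\in T$, choose a formal
arc $z+\varepsilon v+\varepsilon^2v'+\cdots$ on $V$. The value of $f$ on it is
zero, and the coefficient of $\varepsilon^2$ in that value is $f(v)$. Therefore
$W$ vanishes on $T$, and \ref{ch:low} gives $\dim[T,T]\le c$. For $y\in T$ we
get $\dim[y,L_1]\le\dim[y,T]+\dim(L_1/T)\le2c$.
\end{proof}

\section{Koszul cycles}\label{sec:cycles}

In this section $\Lambda$ is the exterior algebra on variables
$\xi_1,\dots,\xi_n$ of bidegree $(1,1)$, and $\Omega=Q\otimes_k\Lambda$ is the
Koszul complex with $\dd(\xi_i)=x_i$. We set $K=R\otimes_Q\Omega$, so that
$\beta_{i,j}=\rank_k\HH_i(K)_j$. For $f\in Q$ we write
$df=\sum_i(\partial f/\partial x_i)\xi_i$.

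\begin{chunk}\label{ch:phi}
The following elements of $L\otimes\Omega$ are unaffected by linear changes of
variables:
\[
x=\sum_{i=1}^ne_i\otimes x_i\qquad\text{and}\qquad
\theta=-\sum_{i=1}^ne_i\otimes\xi_i\,.
\]
The element $\theta$ is even, and \ref{ch:lie} and \ref{ch:low} yield
\begin{equation}\label{eq:theta}
\dd(\theta)=x\qquad\text{and}\qquad[\theta,x]=-\sum_{j=1}^gu_j\otimes df_j\,.
\end{equation}

A decomposition $L_1=Y\oplus Z$ induces decompositions $x=x_Y+x_Z$ and
$\theta=\theta_Y+\theta_Z$, with $\dd(\theta_Y)=x_Y$ and $\dd(\theta_Z)=x_Z$.
In a basis of $L_1$ adapted to it, $\theta_Y$ involves $\dim Y$ of the
variables $\xi_i$, which we call the \emph{$Y$-variables}, and $\theta_Z$
involves the others. The operators $s=\ad\theta_Y$ and $t=\ad\theta_Z$ are
nilpotent. Using the series
\[
\psi(w)=\exp(w)-\frac{\exp(w)-1}w=\sum_{h\ge1}\frac h{(h+1)!}\,w^h\,,
\]
we define an element of $L_{\ge2}\otimes\Omega$ by the formula
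\begin{equation}\label{eq:phi}
\Phi_{Y,Z}=\psi(s)x_Y+\exp(s)\Big((\exp(t)-1)x_Y+\psi(t)x_Z\Big)\,.
\end{equation}

If the coordinates of $b\in L\otimes\Omega$ lie in some $\Lambda$-submodule of
$\Omega$, then so do those of $s(b)$ and $t(b)$. Since $\psi$ has no constant
term, the coordinates of $\psi(s)x_Y$ therefore lie in the $\Lambda$-submodule
generated by those of $[\theta_Y,x_Y]$; the same holds for $\psi(t)x_Z$ and
$[\theta_Z,x_Z]$. These remarks are used without further mention.
\end{chunk}

\begin{theorem}\label{thm:cycles}
For any decomposition $L_1=Y\oplus Z$, each class in $\HH_i(K)_{i+d}$ is
represented by a $k$-linear combination of products of $d$ coordinates of
$\Phi_{Y,Z}$, each product having homological degree $i$.
\end{theorem}

The proof utilizes the gauge action on solutions of the Maurer--Cartan
equation.

\begin{chunk}\label{ch:gauge}
If $b\in\fg^1(C)$ satisfies \eqref{eq:mc} and $\eta$ is in $\fg^0(C)$, then the
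element
\[
\eta*b=\exp(\ad\eta)\,b-\frac{\exp(\ad\eta)-1}{\ad\eta}\,\dd(\eta)
\]
also satisfies \eqref{eq:mc}; see Goldman and Millson \cite[\S1]{GM}.
\end{chunk}

\begin{proof}[Proof of Theorem \emph{\ref{thm:cycles}}]
Set $C=Q[X]\otimes_Q\Omega$. As $Q[X]$ and $\Omega$ are free resolutions of $R$
and $k$, respectively, the natural maps below are quasi-isomorphisms:
\[
k[X]\xleftarrow{\ \alpha\ }C\xrightarrow{\ \gamma\ }K\,.
\]
View $a$ as an element of $\fg^1(C)$, and write $a=x+a'$ with
$a'=\sum_{v\in X}e_v\otimes v$. The elements $\theta_Y$ and $\theta_Z$ lie in
$\fg^0(C)$, and the definitions give
\begin{align*}
\theta_Z*a&=x_Y+(\exp(t)-1)x_Y+\psi(t)x_Z+\exp(t)a'\,,\\
\theta_Y*(\theta_Z*a)&=\Phi_{Y,Z}+\exp(s)\exp(t)a'\,.
\end{align*}
The last element satisfies \eqref{eq:mc}, by \ref{ch:gauge}, and has no
component in $L_1\otimes C$. By \ref{ch:lie}, it defines a morphism of DG
algebras $\sigma\colon k[X]\to C$.

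The map $\alpha$ annihilates every $x_i$ and $\xi_i$, so it takes that element
to $a'$. This means that $\alpha\sigma$ is the identity map. Hence $\sigma$ is
a quasi-isomorphism, and so is $\gamma\sigma$.

The map $\gamma$ annihilates $X$, so $\gamma\sigma(v)$ is the image in $K$ of
the coordinate of $\Phi_{Y,Z}$ at $e_v$. It remains to recall from
\ref{ch:model} that $k[X]_{i,i+d}$ is spanned by products of $d$ variables.
\end{proof}

\begin{corollary}\label{cor:jacobian}
Each class in $\HH_i(K)_{i+d}$ is represented by an element
\[
\sum_{j_1<\cdots<j_d}\eta_{j_1\cdots j_d}\,df_{j_1}\cdots df_{j_d}
\quad\text{with}\quad\eta_{j_1\cdots j_d}\in\Lambda_{i-d}\,.
\]
In particular, one has $\beta_{i,i+d}\le\binom gd\binom n{i-d}$.
\end{corollary}

\begin{proof}
For $Y=L_1$ and $Z=0$ one has $\Phi_{Y,Z}=\psi(\ad\theta)x$. By
\eqref{eq:theta}, its coordinates lie in $\sum_j\Lambda\,df_j$. The elements
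$df_j$ anticommute and square to zero, so the theorem yields the first
assertion. The displayed elements form a space of dimension at most
$\binom gd\binom n{i-d}$, and the cycles in its image in $K$ map onto
$\HH_i(K)_{i+d}$.
\end{proof}

Jacobians were first used to describe Koszul cycles by Herzog \cite{He}; see
also \cite{HM}. His formula applies to every graded algebra of characteristic
zero, and involves the entries of all the differentials of a free resolution.
Corollary \ref{cor:jacobian} involves only the defining equations, with
coefficients in $\Lambda$, and this is what makes a count possible. For $d>i$
it recovers the vanishing of $\beta_{i,j}$ for $j>2i$. Generators for the
homology in the cases $d=i$ and $d=i-1$ were found in \cite{ACI} and
\cite[3.1]{BDGMS}, respectively.

\begin{corollary}\label{cor:height}
One has $\beta_{i,i+d}=0$ for $d>2c$, and $\beta_i\le8^c\binom{n+c}i$.
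\end{corollary}

\begin{proof}
Let $T$ be as in Lemma \ref{lem:tangent} and let $T'$ be a complement of $T$ in
$L_1$. As $[\theta_T,x_T]$ lies in $[T,T]\otimes\Omega_{1,2}$, its coordinates
are $k$-linear combinations of $c$ elements $\omega_1,\dots,\omega_c$ of
$\Omega_{1,2}$.

By \eqref{eq:phi}, the coordinates of $\Phi_{T,T'}$ lie in the ideal generated
by $\omega_1,\dots,\omega_c$ and the $T'$-variables. These are $2c$ elements of
odd homological degree, so the $(2c+1)$st power of that ideal is zero. Theorem
\ref{thm:cycles} gives the first assertion.

Now interchange the two subspaces. The coordinates of $x_{T'}$ are spanned by
$c$ linear forms $l_1,\dots,l_c$. By \eqref{eq:phi}, the coordinates of
$\Phi_{T',T}$ lie in $\sum_j\Lambda l_j+\sum_j\Lambda\omega_j$. In view of the
theorem and the first assertion, every class in $\HH_i(K)$ is represented by a
linear combination of elements
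\[
\mu\,\eta\,\omega_{j_1}\cdots\omega_{j_q}\quad\text{with}\quad
j_1<\cdots<j_q\quad\text{and}\quad\eta\in\Lambda_{i-q}\,,
\]
where $\mu$ is a monomial of degree at most $2c$ in $l_1,\dots,l_c$. They span
a space of dimension at most
\[
\binom{3c}c\sum_q\binom cq\binom n{i-q}\le8^c\binom{n+c}i\,.\qedhere
\]
\end{proof}

\section{Centralizers}\label{sec:central}

In this section $\zeta$ is an element of $L_1$ such that
$\ad\zeta\colon L_1\to L_2$ has the maximal rank, $\ell$. Its kernel is denoted
$Z_\zeta$; this is a subspace of codimension $\ell$ in $L_1$. For
$y_1,\dots,y_h$ in $Z_\zeta$ we consider the operator on $L$ given by
\[
\pi(y_1\wedge\cdots\wedge y_h)=\frac1{h!}\sum_{\rho\in S_h}
\operatorname{sgn}(\rho)\,\ad y_{\rho(1)}\cdots\ad y_{\rho(h)}\,,
\]
and extend $\pi$ linearly to the exterior algebra of $Z_\zeta$.

\begin{theorem}\label{thm:central}
The space $Z_\zeta$ has the following properties.
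\begin{enumerate}[\rm(1)]
\item
$[Z_\zeta,L_1]\subseteq[\zeta,L_1]$.
\item
$[Z_\zeta,[Z_\zeta,Z_\zeta]]=0$.
\item
If $y_1,\dots,y_h\in Z_\zeta$ and $r\ge1$ satisfy $\dim[y_i,L_1]\le r$ for each
$i$, and $\pi(y_1\wedge\cdots\wedge y_h)$ is not zero on $L_1$, then
$h\le11+3\log_2r$.
\end{enumerate}
\end{theorem}

Part (1) is a classical property of linear spaces of matrices. The idea behind
(3), that the kernel attached to a general vector by a system of quadrics acts
through a Clifford algebra, comes from Landsberg's work \cite{La} on degenerate
secant varieties. Here the Clifford relations are supplied by (2), which
depends on the finiteness of the resolution of $R$.

\begin{proof}
Set $\delta=\ad\zeta$ and $M_h=\delta^h(L_1)\subseteq L_{h+1}$ for $h\ge0$.

(1) Choose $w_1,\dots,w_\ell\in L_1$ whose images under $\delta$ form a basis
of $M_1$. Suppose that $[w,y]\notin M_1$ holds for some $w\in L_1$ and
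$y\in Z_\zeta$. The vectors
\[
[\zeta+\lambda w,w_1]\,,\ \dots\,,\ [\zeta+\lambda w,w_\ell]\,,\ [w,y]
\]
are linearly independent for $\lambda=0$, hence also for some $\lambda\ne0$.
As $[\zeta+\lambda w,y]=\lambda[w,y]$, all of them then lie in
$[\zeta+\lambda w,L_1]$. This contradicts the maximality of $\ell$.

(2) For $y\in Z_\zeta$ the operators $\ad y$ and $\delta$ anticommute, so (1)
gives
\begin{equation}\label{eq:shift}
[y,M_h]=\delta^h([y,L_1])\subseteq M_{h+1}\quad\text{for all}\quad h\ge0\,.
\end{equation}
Let $\fz$ be the Lie subalgebra generated by $Z_\zeta$. One has
$\fz_{h+1}=[Z_\zeta,\fz_h]$ for $h\ge1$, hence $\fz_{h+1}\subseteq M_h$. One
also has $\delta(\fz)=0$, because $\delta$ is a derivation. The maps
$\delta\colon M_h\to M_{h+1}$ are surjections of finite-dimensional spaces, so
they are bijective for $h\gg0$. It follows that $\fz_h=0$ holds for $h\gg0$.

Assume $\fz_3\ne0$, and let $h\ge3$ be the largest odd integer with
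$\fz_h\ne0$. Lemma \ref{lem:square} gives $\fz_{2h}\ne0$, and this implies
$\fz_{2h-1}\ne0$. Since $2h-1$ is odd and exceeds $h$, we have a contradiction.

(3) By (2), for $y,y'\in Z_\zeta$ the anticommutator of $\ad y$ and $\ad y'$,
which is $\ad[y,y']$, commutes with $\ad y''$ for all $y''\in Z_\zeta$. These
operators thus satisfy the relations of a Clifford algebra over a commutative
ring. The standard formula for the exterior product in a Clifford algebra then
gives
\begin{equation}\label{eq:clifford}
2\pi(y\wedge\omega)=\ad y\circ\pi(\omega)+(-1)^q\,\pi(\omega)\circ\ad y
\quad\text{for}\quad\omega\in{\textstyle\bigwedge^q}Z_\zeta\,.
\end{equation}

If $\omega$ is homogeneous and $\pi(\omega)$ vanishes on $L_1$, then it
vanishes on every $M_h$, because it commutes with $\delta$ up to sign. By
\eqref{eq:shift} and \eqref{eq:clifford}, $\pi(y\wedge\omega)$ then vanishes on
$L_1$ as well. Such elements $\omega$ therefore span an ideal $N$ of the
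exterior algebra.

We may assume $h\ge2$; set $q=\lfloor h/2\rfloor$. For each $q$-element subset
$I$ of $\{1,\dots,h\}$, let $y_I$ be the exterior product of the $y_i$ with
$i\in I$. The elements $y_I$ are linearly independent modulo $N$. Indeed,
multiplying a relation by the product complementary to $y_I$ shows that the
coefficient of $y_I$ is zero, as $y_1\wedge\cdots\wedge y_h\notin N$.

Thus the $\binom hq$ linear maps $\pi(y_I)\colon L_1\to M_q$ are linearly
independent. They vanish on the common kernel of $\ad y_1,\dots,\ad y_h$ in
$L_1$, which has codimension at most $hr$. By \eqref{eq:shift}, they take values
in $\sum_i\delta^{q-1}([y_i,L_1])$, which has dimension at most $hr$. We obtain
\[
\frac{2^h}{h+1}\le\binom hq\le h^2r^2\,.
\]
The sequence $h^2(h+1)2^{-h/3}$ attains its maximum at $h=13$, where its value
is less than $2^7$. Hence $2^{2h/3}\le2^7r^2$ holds, and this yields the
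desired bound.
\end{proof}

\section{Projective dimension}\label{sec:pd}

We now bound the length of each row of the Betti table of $R$. The notation of
the preceding section stays in force.

\begin{theorem}\label{thm:rows}
If $\beta_{i,i+d}\ne0$, then the following inequalities hold.
\begin{enumerate}[\rm(1)]
\item $i\le3\ell$.
\item $i\le\ell+d\,(11+3\log_2\ell)$.
\item $i\le\ell+c+d\,(14+3\log_2c)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z$ be a subspace of $Z_\zeta$, to be specified below, and $Y$ a complement
of $Z$ in $L_1$. Theorem \ref{thm:central}(2) gives $t^2(x_Z)=0$, whence
$\psi(t)x_Z=\frac12t(x_Z)=(\exp(t)-1)(\frac12x_Z)$. Formula \eqref{eq:phi}
becomes
\[
\Phi_{Y,Z}=\psi(s)x_Y+\exp(s)(\exp(t)-1)\big(x_Y+\tfrac12x_Z\big)\,.
\]

By Theorem \ref{thm:cycles}, some product of $d$ coordinates of $\Phi_{Y,Z}$ is
a non-zero element of $\Omega$ of homological degree $i$. As $k$ is infinite,
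it remains non-zero when suitable scalars are substituted for $x_1,\dots,x_n$.
This substitution turns $\Phi_{Y,Z}$ into an element of $L\otimes\Lambda$ of
the form
\begin{equation}\label{eq:special}
\Phi=\psi(s)(w'\otimes1)+\exp(s)(\exp(t)-1)(w\otimes1)
\quad\text{with}\quad w,w'\in L_1\,.
\end{equation}
Thus, some product of $d$ coordinates of $\Phi$ is a non-zero element of
$\Lambda_i$.

(1) Take $Z=Z_\zeta$, so that $\dim Y=\ell$. Write $Z=Z_0\oplus Z_1$, with
\[
Z_0=\{y\in Z\mid[y,w]=0\}\,.
\]
One has $\dim Z_1\le\dim[w,L_1]\le\ell$. Let $\theta_Z=\theta_0+\theta_1$ be
the induced decomposition. By Theorem \ref{thm:central}(2), the element
$[\theta_1,\theta_0]$ commutes with $\theta_0$ and $\theta_1$, so
\[
\exp(t)=\exp(\ad\theta_1)\,\exp\big(-\tfrac12\ad[\theta_1,\theta_0]\big)\,
\exp(\ad\theta_0)\,.
\]
The last factor fixes $w\otimes1$, by the choice of $Z_0$.

Let $\Gamma$ be the subalgebra of $\Lambda$ spanned by the monomials in which
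the number of $Z_0$-variables does not exceed the number of $Z_1$-variables.
The coordinates of $\theta_Y$, $\theta_1$, and $[\theta_1,\theta_0]$ lie in
$\Gamma$. By \eqref{eq:special} and the preceding formula, so do those of
$\Phi$. We get $\Gamma_i\ne0$, and this implies
$i\le\dim Y+2\dim Z_1\le3\ell$.

(2) and (3). Suppose that $r\ge1$ satisfies $\dim[y,L_1]\le r$ for all
$y\in Z$. If $e_1,\dots,e_b$ is a basis of $Z$, then one has
\[
t^h(w\otimes1)=\pm\,h!\sum_{1\le i_1<\cdots<i_h\le b}
\pi(e_{i_1}\wedge\cdots\wedge e_{i_h})(w)\otimes\xi_{i_1}\cdots\xi_{i_h}\,.
\]
By Theorem \ref{thm:central}(3), this is zero for $h>11+3\log_2r$. The operator
$s$ introduces only $Y$-variables, so \eqref{eq:special} shows that each
coordinate of $\Phi$ has degree at most $11+3\log_2r$ in the $Z$-variables. It
follows that
\[
i\le\dim Y+d\,(11+3\log_2r)\,.
\]

For (2), take $Z=Z_\zeta$ and $r=\ell$. For (3), take $Z=Z_\zeta\cap T$, with
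$T$ from Lemma \ref{lem:tangent}. One then has $\dim Y\le\ell+c$, and the lemma
allows the choice $r=2c$.
\end{proof}

\section{Betti numbers}\label{sec:betti}

In this section we complete the proof of the Main Theorem and compare it with
the inequalities \eqref{eq:aci}.

\begin{proof}[Proof of Main Theorem]
The depth of $R$ is $n-p$ and $k$ is infinite, so $Q$ contains an $R$-regular
sequence of $n-p$ linear forms. Let $\overline Q$ and $\overline R$ denote the
corresponding quotients. The ring $\overline Q$ is a polynomial ring in $p$
variables, and $\overline R$ is Koszul; see \cite{BF}. The graded Betti numbers
and the codimension of $\overline R$ over $\overline Q$ are those of $R$ over
$Q$. Corollaries \ref{cor:jacobian} and \ref{cor:height}, applied to
$\overline R$, give
\begin{equation}\label{eq:reduced}
\beta_{i,i+d}\le\binom gd\binom p{i-d}\qquad\text{and}\qquad
\beta_i\le8^c\binom{p+c}i\,.
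\end{equation}

(1) Sum the first inequality over $d$ and use Vandermonde's identity.

(2) Theorem \ref{thm:rows}(1) gives $p\le3\ell\le3g$. When $R$ is
Cohen-Macaulay one has $p=c\le g$. In both cases the bound on $\beta_i$ follows
from (1).

(3) Choose $d$ with $\beta_{p,p+d}\ne0$. Corollary \ref{cor:height} gives
$d\le2c$, so Theorem \ref{thm:rows}(3) yields
\[
p+c\le\ell+2c+2c\,(14+3\log_2c)=\ell+c\,(30+6\log_2c)\,.
\]
Thus $p+c\le m$ holds. The second inequality in \eqref{eq:reduced} now gives
the bound on $\beta_i$, and summation over $i$ gives the last assertion.
\end{proof}

The number $g-\ell$ is the height of the ideal of algebraic relations among
$f_1,\dots,f_g$. When it is large enough, the error terms are absorbed.

\begin{corollary}\label{cor:exact}
With $m$ as in the Main Theorem, the following assertions hold.
\begin{enumerate}[\rm(1)]
\item If $g\ge3\ell$ or $g\ge m-c$, then $p\le g$.
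\item If $g\ge m+3c$, then $\sum_i\beta_i\le2^g$.
\item If $g>m$, then $\beta_i\le\binom gi$ for all $i\ge3c/\log_2(g/m)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two assertions are immediate. For the last one, use the inequality
$\binom mi\le(m/g)^i\binom gi$, which is valid for $m\le g$.
\end{proof}

The leading terms in part (3) of the Main Theorem cannot be lowered.

\begin{example}\label{ex:sharp}
For $1\le c\le g$, let $J$ be the ideal
\[
(y_0y_1,\dots,y_0y_{g-c+1},\,z_1^2,\dots,z_{c-1}^2)\,,
\]
where the $y_i$ and $z_j$ are distinct variables. It has height $c$ and
$\ell=g$, and it defines a Koszul algebra. Its Taylor resolution is minimal, so
$\beta_i=\binom gi$ for all $i$.

Therefore, among the Koszul algebras with given $c$ and $g$, the largest
projective dimension lies between $g$ and $g+O(c\log c)$, and the largest sum
of Betti numbers lies between $2^g$ and $2^{g+O(c\log c)}$.
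\end{example}

\begin{chunk}\label{ch:nonkoszul}
Without the Koszul hypothesis the situation is quite different. McCullough
\cite{Mc} constructs ideals of height $c$, generated by $g$ quadrics, whose
quotients have projective dimension $c(g-c+1)$. Upper bounds that are linear in
$g$ are given in \cite{HMMS} for height two, where the sharp bound is $2g-2$,
and in \cite{GMM} for height three. The bound of Ananyan and Hochster
\cite{AH}, which covers all ideals of quadrics, grows faster than any
polynomial in $g$.
\end{chunk}

\begin{chunk}
The error term $O(c\log c)$ is within a logarithmic factor of what can be
proved without deciding the last two inequalities in \eqref{eq:aci}. Indeed,
tensor products over $k$ of Koszul algebras are Koszul, and the numbers $p$,
$g$, $c$, and $\log_2\sum_i\beta_i$ are additive under this operation. Passing
to tensor powers, one sees that a bound $p\le g+o(c)$ for all Koszul algebras
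would imply $p\le g$. Likewise, a bound $\sum_i\beta_i\le2^{g+o(c)}$ would
imply $\sum_i\beta_i\le2^g$.
\end{chunk}

Our estimates for $p$ involve $g$ only through the analytic spread. This
suggests a stronger form of the question on projective dimension.

\begin{question}
Does $p\le\ell$ hold for every Koszul algebra?
\end{question}

The exponentials in \eqref{eq:phi} require characteristic zero, but the
statement of the Main Theorem makes sense over any field, with $\ell$ the
analytic spread of $J$.

\begin{question}
Does the Main Theorem hold in positive characteristic?
\end{question}

\end{document}
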